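\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=22mm]{geometry}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem*{theorem*}{\bf Theorem}
\newtheorem{conjecture}[theorem]{\bf Conjecture}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{fact}[theorem]{\bf Fact}
\newtheorem{lemma}[theorem]{\bf Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\cost}{cost}

\title{Embedding trees and closing cycles in Eulerian digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that an Eulerian digraph of average outdegree greater than $70k$ contains every oriented tree with $k$ edges, embedded so that each vertex of the tree can reach each other one by a directed path with no internal vertex in the tree. In particular, every Eulerian digraph of average outdegree $d>0$ has a directed cycle of length at least $d/70$. This proves a 1996 conjecture of Bollob\'as and Scott. We also prove a weighted version, and deduce that every $n$-vertex Eulerian digraph has a fractional decomposition into $O(n)$ directed cycles.

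The main tool is a rough structure theorem for Eulerian digraphs, which comes from shortest paths under random vertex weights. We combine it with the random ordering method from the recent proof of the Erd\H{o}s-S\'os Conjecture.
\end{abstract}

\section{Introduction}
A recurring theme of extremal graph theory is that large average degree forces large sparse subgraphs. The model results are two theorems of Erd\H{o}s and Gallai~\cite{EG}: a graph of average degree $d\ge 2$ contains a path of length at least $d$, and it contains a cycle of length at least $d$. Erd\H{o}s and S\'os conjectured that the first theorem extends to all trees. Pokrovskiy~\cite{hyper,notes} proved this for large trees of bounded degree, building on work of Besomi, Pavez-Sign\'e, and Stein~\cite{BPS}. His approach is to delete a few edges so that the remaining components have small covers and are well connected, and then to work inside one component. Christoph, M\"uyesser, and Wigderson~\cite{CMW} developed the same approach for cycles, and Reed and Stein~\cite{ReedStein} settled the conjecture for large dense graphs. In 2026 the whole conjecture was proved by GPT-6 Astra, by an argument about orderings of the vertex set (see Riordan and Scott~\cite{RS}).

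In digraphs, average degree alone does not even force a directed path of length two. The natural setting for these questions is that of \emph{Eulerian} digraphs, in which every vertex has equal indegree and outdegree. They include all graphs, by replacing each edge with two opposite edges. Bollob\'as and Scott predicted that the Erd\H{o}s-Gallai theorems survive here, up to a constant factor.

\begin{conjecture}[Bollob\'as, Scott, \cite{BS}]\label{conj:BS}
There is $c>0$ such that every Eulerian digraph of average outdegree $d>0$ has a directed cycle of length at least $cd$.
\end{conjecture}

Huang, Ma, Sh apira, Sudakov, and Yuster~\cite{HMSSY} found a cycle of length $\Omega(\sqrt d)$ and proved the conjecture for dense digraphs. Knierim, Larcher, Martinsson, and Noever~\cite{KLMN} showed that an Eulerian digraph with $n$ vertices and maximum degree $\Delta$ decomposes into $O(n\log \Delta)$ cycles, which gives a cycle of length $\Omega(d/\log\Delta)$. The weaker question about paths was studied in~\cite{JST,KLM}, and it has now been answered exactly, for all trees at once.

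\begin{theorem}[GPT-6 Astra; see Mubayi and Verstraete~\cite{MV}, and~\cite{RS}]\label{thm:MV}
Every $n$-vertex Eulerian digraph with more than $(k-1)n$ edges contains every oriented tree with $k$ edges.
\end{theorem}

Conjecture~\ref{conj:BS} itself is recorded as open in~\cite{RS}. The obstacle is that a long path need not extend to a cycle, since every route from its end back to its start may run into the path. Our main result removes this obstacle for all trees. Call a set $S$ of vertices of a digraph $D$ \emph{closable} if, for all distinct $a,b\in S$, there is a directed path in $D$ from $a$ to $b$ with no internal vertex in $S$. A subdigraph is closable if its vertex set is.

\begin{theorem}[Closable trees]\label{thm:main}
Every $n$-vertex Eulerian digraph with more than $70kn$ edges contains a closable copy of every oriented tree with $k$ edges.
\end{theorem}

Disjoint complete digraphs show that this is optimal apart from the constant $70$, which we have not tried to optimise. Taking the tree to be a directed path proves Conjecture~\ref{conj:BS}.

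\begin{theorem}[Long cycles]\label{thm:cycle}
Every Eulerian digraph of average outdegree $d>0$ has a directed cycle of length at least $d/70$.
\end{theorem}

More generally, let $H$ be any orientation of a connected graph with $k+1$ edges and exactly one cycle. Theorem~\ref{thm:main} shows that an Eulerian digraph of average outdegree above $70k$ contains a subdivision of $H$ in which only one prescribed edge of the cycle may be subdivided.

The following example shows why the usual undirected methods do not apply. Take disjoint sets $V_1,\dots,V_s$ of size $N$, and direct an $s$-regular bipartite graph from each $V_i$ to $V_{i+1}$. Add a vertex $z$. Using new middle vertices, add $s$ paths of length two from $z$ to each vertex of $V_1$, and $s$ paths of length two from each vertex of $V_s$ to $z$. The result is Eulerian, its average outdegree exceeds $s/3$, and its directed paths have length $O(s)$. However, it has no subdigraph of minimum outdegree two, so there is nowhere to run a greedy embedding. For large $N$ the graph between the layers can have arbitrarily large girth, so one cannot pass to dense pieces as in~\cite{hyper,notes}. Finally, every directed cycle contains $z$, so one cannot ask for the paths joining different pairs in Theorem~\ref{thm:main} to be disjoint.

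What does survive from~\cite{notes} is the idea of deleting a few edges to make the components well connected. There this means being cut-dense, in the sense of Conlon, Fox, and Sudakov~\cite{CFS}. We instead allow connections to leave the component, and then only $O(n)$ edges need to be deleted, however large the degrees are.

\begin{theorem}[Structure theorem]\label{thm:structure}
Let $D$ be an $n$-vertex Eulerian digraph, and let $R$ contain each vertex independently with probability $p\in(0,1]$. One can delete a random set of edges, of expected size at most $4n/p$, so that the vertex set $U$ of each remaining component has the following property. For all distinct $a,b\in U$, there is a directed path in $D$ from $a$ to $b$ with no internal vertex in $U\setminus R$.
\end{theorem}

A tree is \emph{antidirected} if it has no directed path of length two. For such trees, Theorem~\ref{thm:structure} can be used as a black box, and it gives the asymptotically optimal constant in Theorem~\ref{thm:main}.

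\begin{corollary}\label{cor:anti}
If $k\ge 1$ and $d-6\sqrt d\ge k$, then every Eulerian digraph of average outdegree $d$ contains a closable copy of every antidirected tree with $k$ edges.
\end{corollary}

For general trees we cannot simply combine Theorems~\ref{thm:MV} and~\ref{thm:structure}, because what remains after deleting $R$ is no longer Eulerian. It is balanced only on average, and we will have to show that the imbalance is almost uncorrelated with the difficulty of embedding the tree.

Bollob\'as and Scott also conjectured that every $n$-vertex Eulerian digraph decomposes into $O(n)$ directed cycles. This is the directed form of a conjecture of Erd\H{o}s and Gallai, for which a proof was recently given by Kim~\cite{Kim}. We do not prove the directed decomposition conjecture, but we do prove its fractional relaxation. It follows from a directed analogue of the theorem of Bondy and Fan~\cite{BF} on heavy cycles.

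\begin{theorem}[Heavy cycles]\label{thm:heavy}
Let $D$ be an $n$-vertex Eulerian digraph with at least one edge.
\begin{enumerate}[(i)]
\item For every $y:E(D)\to\mathbb{R}_{\ge0}$, some directed cycle $C$ has $y(C)\ge y(D)/(140n)$.
\item The directed cycles of $D$ can be given non-negative weights, with sum at most $140n$, so that the cycles through each edge have total weight exactly $1$.
\end{enumerate}
\end{theorem}

Several ideas in the proof come from earlier work. The induction on rooted trees is that of the proof of the Erd\H{o}s-S\'os Conjecture, and Lemma~\ref{lem:glue} adapts the rearrangement argument of Riordan and Scott~\cite{RS}. Lemma~\ref{lem:pin} takes over the role of a lemma from~\cite{MV} that compares in-neighbours with out-neighbours. The proof of Lemma~\ref{lem:variation} is related to the Isolation Lemma~\cite{MVV} and to graph decompositions by random shifts~\cite{MPX}. Closing paths into cycles through a random vertex set is a well-known strategy, used for example by Buci\'c and Montgomery~\cite{BM}.

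\section{Preliminary lemmas}
Digraphs are finite and have no loops or parallel edges, but may contain both $uv$ and $vu$. Components and connectedness refer to the underlying graph, and Eulerian digraphs need not be connected. We write $N^+(v)$ and $N^-(v)$ for the out-neighbourhood and in-neighbourhood of $v$. In an Eulerian digraph, $d(v)$ denotes their common size. From now on all paths, walks and cycles are directed. For a function $y$ on edges and a subdigraph $H$, we set $y(H)=\sum_{e\in E(H)}y(e)$. We write $t_+=\max(t,0)$.

We'll use two standard properties of Eulerian digraphs.

\begin{fact}\label{fact:euler}
Let $D$ be an Eulerian digraph.
\begin{enumerate}[(i)]
\item The edges of $D$ can be partitioned into cycles. In particular, each component is strongly connected.
\item For every $f:V(D)\to\mathbb R$ we have $\sum_{uv\in E(D)}|f(u)-f(v)|=2\sum_{uv\in E(D)}(f(u)-f(v))_+$.
\end{enumerate}
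\end{fact}
\begin{proof}
For (i), remove cycles one at a time. For (ii), use $|t|=2t_+-t$ and $\sum_{uv\in E(D)}(f(u)-f(v))=0$.
\end{proof}

The next fact compares one value of a function with its average. For $c\in[0,2]$, define $h_c(t)=t$ if $t<c$, and $h_c(t)=t-2$ if $t\ge c$.

\begin{fact}\label{fact:parts}
Let $g:[0,2]\to\mathbb R$ be continuous and piecewise affine, and let $X$ be uniform on $[0,2]$. Then $g(c)-\E g(X)=\E[h_c(X)g'(X)]$ for every $c\in[0,2]$.
\end{fact}
\begin{proof}
Integration by parts gives $\int_0^c tg'(t)\,dt=cg(c)-\int_0^c g$ and $\int_c^2(t-2)g'(t)\,dt=(2-c)g(c)-\int_c^2 g$. Add these and divide by $2$.
\end{proof}

\subsection{Distances and spread}\label{sec:dist}
Let $D$ be a connected Eulerian digraph. Fix a \emph{base vertex} $\rho$ and weights $\omega:V(D)\to[0,1]$. For a vertex $a$, define
\[
F^+(a)=\min_{Q\text{ from $a$ to $\rho$}}\ \sum_{z\in V(Q)\setminus\{a\}}\omega(z),
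\qquad
F^-(a)=\min_{Q\text{ from $\rho$ to $a$}}\ \sum_{z\in V(Q)\setminus\{a\}}\omega(z),
\]
where $Q$ ranges over paths. Paths attaining these minima are called \emph{geodesics}. Note that neither $F^+(a)$ nor $F^-(a)$ depends on $\omega(a)$. Reversing all edges of $D$ exchanges $F^+$ and $F^-$, so every statement about $F^+$ has a counterpart for $F^-$.

\begin{fact}\label{fact:geodesic}
\leavevmode
\begin{enumerate}[(i)]
\item If $vw\in E(D)$, then $F^+(v)\le \omega(w)+F^+(w)$.
\item If $z$ comes strictly before $z'$ on a geodesic to $\rho$, then $F^+(z)\ge \omega(z')+F^+(z')$.
\end{enumerate}
\end{fact}
\begin{proof}
The weights are non-negative, so shortening a walk to a path with the same ends does not increase its weight. This gives (i). It also shows that every final segment of a geodesic to $\rho$ is a geodesic, which gives (ii).
\end{proof}

\begin{definition}
The \emph{spread} of a non-empty set $S\subseteq V(D)$ is
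\[
\spr(S)=\max_{a,b\in S}\ \max\big(F^+(a)-F^+(b),\ F^-(a)-F^-(b)\big).
\]
\end{definition}

We abbreviate $\spr(\{u,v\})$ to $\spr(u,v)$. The triangle inequality gives
\begin{equation}\label{eq:subadd}
\spr(S\cup S')\le \spr(S)+\spr(S')\qquad\text{whenever }S\cap S'\ne\emptyset .
\end{equation}
Small spread will be our certificate for closability.

\begin{lemma}\label{lem:close}
Let $\spr(S)<1$, and let $a,b\in S$ be distinct. Then there is a path from $a$ to $b$ on which every internal vertex belonging to $S$ has weight less than $1$. In particular, if all vertices of $S$ have weight $1$, then $S$ is closable.
\end{lemma}
\begin{proof}
Follow a geodesic from $a$ to $\rho$ and then a geodesic from $\rho$ to $b$, and shorten this walk to a path. Let $z\in S$ be an internal vertex of the path, so $z\ne a,b$. If $z$ is on the first geodesic, then Fact~\ref{fact:geodesic}(ii) gives $\omega(z)\le F^+(a)-F^+(z)<1$. If it is on the second, then similarly $\omega(z)\le F^-(b)-F^-(z)<1$.
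\end{proof}

We'll also need to bound the weight that a geodesic can collect in a neighbourhood.

\begin{lemma}\label{lem:collect}
For every geodesic $Q$, vertex $v$, and set $N\subseteq V(D)$, we have
\[
\sum_{u\in V(Q)\cap N}\omega(u)\le 3+\sum_{u\in N}\spr(u,v).
\]
\end{lemma}
\begin{proof}
By symmetry, suppose that $Q$ is a geodesic to $\rho$. By Fact~\ref{fact:geodesic}(ii), the intervals $[F^+(u),F^+(u)+\omega(u))$ for $u\in V(Q)$ are pairwise disjoint. Those with $\spr(u,v)<1$ lie in $[F^+(v)-1,F^+(v)+2]$, so their lengths sum to at most $3$. Every other vertex $u$ has $\omega(u)\le1\le\spr(u,v)$.
\end{proof}

\section{The structure theorem}
Here we prove Theorem~\ref{thm:structure} and Corollary~\ref{cor:anti}. Say that $\omega$ is \emph{$p$-random} if it is generated as follows. Put each vertex into a set $R$ independently with probability $p$. Give the vertices of $R$ independent uniform weights in $[0,1)$, and give all other vertices weight $1$. The next lemma shows that the resulting distances change very little along a typical edge.

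\begin{lemma}\label{lem:variation}
Let $D$ be a connected $n$-vertex Eulerian digraph with any base vertex, and let $\omega$ be $p$-random. For each $F\in\{F^+,F^-\}$,
\[
\E\sum_{vw\in E(D)}|F(v)-F(w)|\le \frac{2n}{p}.
\]
\end{lemma}
\begin{proof}
By symmetry we may take $F=F^+$. By Fact~\ref{fact:euler}(ii), it is enough to prove that each vertex $v$ satisfies
\begin{equation}\label{eq:local}
\sum_{w\in N^+(v)}\E\,(F(v)-F(w))_+\le \frac1p .
\end{equation}
This is clear for $v=\rho$, as $F(\rho)=0$. So let $v\neq\rho$.

For $w\in N^+(v)$, define $G_w$ in the same way as $F(v)$, but using only paths that avoid $w$. If there are no such paths, set $G_w=\infty$. Let $\mathcal A_w$ be the event that $\omega(w)+F(w)<G_w$.

At most one of the events $\mathcal A_w$ occurs. To see this, take a geodesic from $v$ to $\rho$, let $w_0$ be the last out-neighbour of $v$ on it, and replace the segment from $v$ to $w_0$ by the edge $vw_0$. The result is a geodesic avoiding every $w\in N^+(v)\setminus\{w_0\}$. For each such $w$, Fact~\ref{fact:geodesic}(i) gives $G_w=F(v)\le\omega(w)+F(w)$, so $\mathcal A_w$ fails.

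Next, neither $G_w$ nor $F(w)$ depends on $\omega(w)$. Also $\Prob(\omega(w)<t)\ge p\min(1,t_+)$ for every $t$. Conditioning on all the other weights, we obtain
\[
\Prob(\mathcal A_w)\ \ge\ p\,\E\min\big(1,(G_w-F(w))_+\big)\ \ge\ p\,\E\,(F(v)-F(w))_+ .
\]
The second inequality uses $G_w\ge F(v)$ and $F(v)-F(w)\le\omega(w)\le1$. Summing over $w$ and using $\sum_w\Prob(\mathcal A_w)\le1$ proves~\eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Treating the components separately, we may suppose that $D$ is connected. Generate $p$-random weights from $R$, and independently choose $\theta\in[0,1]$ uniformly. Partition the vertices according to the pair
\[
\big(\lfloor F^+(v)+\theta\rfloor,\ \lfloor F^-(v)+\theta\rfloor\big),
\]
and delete all edges between different parts. Given the weights, an edge $vw$ is deleted with probability at most $|F^+(v)-F^+(w)|+|F^-(v)-F^-(w)|$. By Lemma~\ref{lem:variation}, the expected number of deleted edges is at most $4n/p$. Each remaining component lies in one part, so it has spread less than $1$. Vertices outside $R$ have weight $1$, and so Lemma~\ref{lem:close} provides the required paths.
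\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anti}]
We use the following theorem from~\cite{RS,SSW}: every $n$-vertex digraph with more than $(k-1)n$ edges contains every antidirected tree with $k$ edges.

The hypothesis implies $d>36$. Apply Theorem~\ref{thm:structure} with $p=\sqrt{2/d}$, and also delete every edge meeting $R$. The expected number of edges left is at least
\[
(1-2p)dn-4n/p=\big(d-4\sqrt{2d}\big)n>kn .
\]
So for some outcome the remaining edges contain a copy of the tree. This copy avoids $R$ and lies in one of the components given by Theorem~\ref{thm:structure}. Hence it is closable.
\end{proof}

\section{Embedding closable trees}\label{sec:trees}
We now turn to Theorem~\ref{thm:main}. Each vertex will get a random label. Vertices with small labels are used for the tree, while vertices with large labels form the set $R$ of the previous section. We define the cost of a copy of a rooted tree, and show that the expected cost of the cheapest copy grows slowly as the tree is built up. Throughout the lemmas of this section, $D$ is a connected $n$-vertex Eulerian digraph with a fixed base vertex.

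\subsection{Labels and costs}
A \emph{labelling} is a vector $x\in[0,2]^{V(D)}$. It determines weights
\[
\omega(z)=\min(1,\,2-x_z),
\]
and hence distances and spreads as in Section~\ref{sec:dist}. A vertex $z$ is \emph{free} if $x_z\le1$, which is the same as $\omega(z)=1$. For $v\in S\subseteq V(D)$, define
\[
\cost_v(S)=\min\Big(1,\ \max\big(\spr(S),\ \max_{z\in S\setminus\{v\}}x_z\big)\Big),
\]
where a maximum over the empty set is $0$. Costs have the following two properties.

\begin{fact}\label{fact:cost}
Let $u\in S$ and $\cost_u(S)<1$.
\begin{enumerate}[(i)]
\item If $u$ is free, then $S$ is closable.
\item If $x_u=0$ and $x_v=1$, then $v\notin S$ and $\cost_v(S\cup\{v\})\le\cost_u(S)+\spr(u,v)$.
\end{enumerate}
\end{fact}
\begin{proof}
In (i), all vertices of $S$ have weight $1$ and $\spr(S)<1$, so Lemma~\ref{lem:close} applies. In (ii), every label on $S$ is at most $\cost_u(S)<1$. Thus $v\notin S$, and the inequality follows from~\eqref{eq:subadd}.
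\end{proof}

We write $\E$ for expectation when the labels are independent and uniform on $[0,2]$. We write $\E_v$ when $x_v$ is instead set to $1$, and $\E_v[\,\cdot\mid x_u=c]$ when in addition $x_u$ is set to $c$. Under $\E$ the weights are $\frac12$-random, so Lemma~\ref{lem:variation} gives
\begin{equation}\label{eq:total}
\sum_{uv\in E(D)}\E\spr(u,v)\le 8n .
\end{equation}
As far as the weights are concerned, setting a label to $0$ or $1$ is the same as conditioning on that vertex being free, which has probability $\frac12$. Spreads are non-negative and depend only on the weights. Therefore, for $u\ne v$,
\begin{equation}\label{eq:cond}
\E_v\spr(u,v)\le 2\,\E\spr(u,v)
\qquad\text{and}\qquad
\E_v[\spr(u,v)\mid x_u=0]\le 4\,\E\spr(u,v).
\end{equation}

\begin{definition}
A \emph{cost function at $v$} is a function of the labelling of the form
\[
\Phi=\min_{1\le i\le r}\big(a_i+\cost_v(S_i)\big),
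\]
where $a_1,\dots,a_r$ are fixed real numbers and $S_1,\dots,S_r$ are fixed sets containing $v$.
\end{definition}

Such a function is continuous and piecewise affine. It does not change when $x_v$ varies within $[0,1]$.

\subsection{Moving the root}
The following lemma bounds the effect of fixing the label of a neighbour of $v$, summed over all choices of that neighbour. It is important that the bound does not depend on the number or the sizes of the sets $S_i$.

\begin{lemma}\label{lem:pin}
Let $\Phi$ be a cost function at $v$, let $N\subseteq V(D)\setminus\{v\}$, and let $c\in\{0,1\}$. Then
\[
\Big|\sum_{u\in N}\big(\E_v[\Phi\mid x_u=c]-\E_v\Phi\big)\Big|\ \le\ 3+2\sum_{u\in N}\E\spr(u,v).
\]
\end{lemma}
\begin{proof}
Set $x_v=1$ and regard $\Phi$ as a function of the other labels. For a function $g$ of these labels, write
\[
Lg=\sum_{u\in N}h_c(x_u)\frac{\partial g}{\partial x_u}.
\]
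Apply Fact~\ref{fact:parts} in the coordinate $x_u$, average over the remaining coordinates, and sum over $u\in N$. This shows that the sum in the statement equals $\E_v[L\Phi]$. By~\eqref{eq:cond}, it is enough to prove that almost every labelling satisfies
\begin{equation}\label{eq:pointwise}
|L\Phi|\le B,\qquad\text{where } B=3+\sum_{u\in N}\spr(u,v).
\end{equation}

The function $\Phi$ is built from affine functions using finitely many sums, differences, minima and maxima. So every point outside a finite union of hyperplanes has a neighbourhood on which the set of free vertices is constant and each minimum and maximum is attained by a fixed term. On this neighbourhood, up to an additive constant, $\Phi$ has one of three forms.
\begin{itemize}
\item It is zero. Then $L\Phi=0$.
\item It is a single label $x_z$. Then $|L\Phi|\le|h_c(x_z)|\le2$.
\item It is $F(a)-F(b)$, where $F\in\{F^+,F^-\}$ and each of $F(a)$, $F(b)$ is attained by a fixed geodesic.
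\end{itemize}
In the third case, let $Q$ be the geodesic attaining $F(a)$. If $u$ is free, then $\omega(u)$ is locally constant. If $u$ is not free, then $x_u>1\ge c$, so $\partial\omega(u)/\partial x_u=-1$ and $h_c(x_u)=x_u-2=-\omega(u)$. Consequently
\[
L\big(F(a)\big)=\sum_{\substack{u\in (V(Q)\setminus\{a\})\cap N\\ u\text{ not free}}}\omega(u),
\]
and this lies in $[0,B]$ by Lemma~\ref{lem:collect}. The same is true of $L(F(b))$, so $|L\Phi|\le B$. This proves~\eqref{eq:pointwise}.
\end{proof}

Applying Lemma~\ref{lem:pin} at both ends of every edge lets us move the root along an edge, at a total cost of $O(n)$.

\begin{lemma}\label{lem:move}
For each vertex $v$, let $\Phi_v$ and $\Psi_v$ be cost functions at $v$, and let $y:E(D)\to\mathbb R$. Suppose that
\begin{equation}\label{eq:hyp}
\Psi_v+y(uv)\le\Phi_u+\spr(u,v)
\end{equation}
for every edge $uv$ and every labelling with $x_u=0$ and $x_v=1$. Then
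\[
\sum_v d(v)\,\E_v\Psi_v+y(D)\ \le\ \sum_v d(v)\,\E_v\Phi_v+70n .
\]
\end{lemma}
\begin{proof}
Average~\eqref{eq:hyp} over the labels of the vertices other than $u$ and $v$, and then sum over all edges $uv$. We estimate the three resulting sums.

For the terms $\Psi_v$, apply Lemma~\ref{lem:pin} at each vertex $v$ with $N=N^-(v)$ and $c=0$. By~\eqref{eq:total}, the errors add up to at most $3n+2\cdot8n=19n$. Hence
\[
\sum_v\sum_{u\in N^-(v)}\E_v[\Psi_v\mid x_u=0]\ \ge\ \sum_v d(v)\,\E_v\Psi_v-19n .
\]
For the terms $\Phi_u$, recall that $\Phi_u$ takes the same value for $x_u=0$ as for $x_u=1$. Applying Lemma~\ref{lem:pin} at each vertex $u$ with $N=N^+(u)$ and $c=1$ gives
\[
\sum_u\sum_{v\in N^+(u)}\E_u[\Phi_u\mid x_v=1]\ \le\ \sum_u d(u)\,\E_u\Phi_u+19n .
\]
The same coefficients $d(\cdot)$ appear in both estimates because $D$ is Eulerian. Finally, by~\eqref{eq:total} and~\eqref{eq:cond}, the terms $\spr(u,v)$ contribute at most $4\cdot8n=32n$. The lemma follows since $19+19+32=70$.
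\end{proof}

\subsection{Joining two trees at the root}
For a rooted oriented tree $T$ and a vertex $v$, let $\Phi_v^T$ be the minimum of $\cost_v(V(T'))$ over all copies $T'$ of $T$ in $D$ rooted at $v$. If there is no such copy, set $\Phi_v^T=1=1+\cost_v(\{v\})$. In both cases $\Phi^T_v$ is a cost function at $v$ with values in $[0,1]$.

\begin{lemma}\label{lem:glue}
Let $T$ be the union of two rooted oriented trees $A$ and $B$ which share only their root. Then every vertex $v$ satisfies $\E_v\Phi_v^T\le\E_v\Phi_v^A+\E_v\Phi_v^B$.
\end{lemma}
\begin{proof}
Set $x_v=1$. Condition on the set $W$ of free vertices other than $v$, and on the labels of the vertices which are not free. This fixes all weights, and hence all spreads. The remaining randomness is a uniform point $x\in(0,1)^W$. We prove the inequality under this conditioning.

Let $\tau=\Phi_v^A(x)$. Define two further points $\bar x,x'\in(0,1)^W$ by
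\[
\bar x_z=1-x_z,
\qquad\qquad
x'_z=\begin{cases}x_z&\text{if }x_z\le\tau,\\ 1+\tau-x_z&\text{if }x_z>\tau.\end{cases}
\]
Clearly $\bar x$ is uniform. We check that $x'$ is uniform too. For $Y\subseteq W$, define $\tau_Y$ in the same way as $\tau$, but using only copies of $A$ inside $Y\cup\{v\}$. Then $\tau_Y$ depends only on the labels in $Y$. A copy of cost $t<1$ uses only labels at most $t$ away from its root. Hence $\{z\in W:x_z\le\tau\}=Y$ holds if and only if
\begin{equation}\label{eq:event}
x_z\le\tau_Y\ \text{ for all }z\in Y
\qquad\text{and}\qquad
x_z>\tau_Y\ \text{ for all }z\in W\setminus Y,
\end{equation}
and in that case $\tau=\tau_Y$. On the event~\eqref{eq:event}, the map $x\mapsto x'$ fixes the labels in $Y$ and reflects each other label within the interval $(\tau_Y,1)$. It is therefore a measure-preserving bijection of this event. These events partition $(0,1)^W$, so $x'$ is uniform.

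Let $\sigma=\Phi_v^B(\bar x)$. We claim that $\Phi_v^T(x')\le\tau+\sigma$. This is trivial if $\tau+\sigma\ge1$, so suppose that $\tau+\sigma<1$. Let $A'$ and $B'$ be copies of $A$ and $B$, rooted at $v$, which attain $\tau$ and $\sigma$. Every vertex $z\ne v$ of $A'$ has $x_z\le\tau$. Every vertex $z\ne v$ of $B'$ lies in $W$ and has $x_z\ge1-\sigma>\tau$. Thus $A'$ and $B'$ meet only at $v$, and their union is a copy of $T$. The non-root vertices of $A'$ have $x'_z\le\tau$, and those of $B'$ have $x'_z=\tau+\bar x_z\le\tau+\sigma$. By~\eqref{eq:subadd}, the union has spread at most $\tau+\sigma$. This proves the claim, and taking expectations proves the lemma.
\end{proof}

\subsection{Building the tree}
The two operations above are enough to build every rooted tree.

\begin{lemma}\label{lem:induction}
Every rooted oriented tree $T$ satisfies $\sum_v d(v)\,\E_v\Phi_v^T\le70\,e(T)\,n$.
\end{lemma}
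\begin{proof}
We use induction on $e(T)$. If $e(T)=0$, then $\Phi_v^T=0$ for all $v$. If the root $r$ has degree at least two, then $T$ is the union of two trees with fewer edges which share only $r$, and we are done by Lemma~\ref{lem:glue}.

So suppose that $r$ has a single neighbour $s$, and let $A=T-r$, rooted at $s$. Reversing all edges of both $D$ and $T$ leaves spreads and costs unchanged. We may therefore assume that the edge is directed from $s$ to $r$. Let $uv\in E(D)$, and take a labelling with $x_u=0$ and $x_v=1$. We claim that
\[
\Phi_v^T\le\Phi_u^A+\spr(u,v).
\]
This is trivial if $\Phi_u^A=1$. Otherwise, take a copy of $A$ rooted at $u$ which attains $\Phi_u^A$. By Fact~\ref{fact:cost}(ii) it avoids $v$, and adding the edge $uv$ gives a copy of $T$ rooted at $v$ of cost at most $\Phi_u^A+\spr(u,v)$. This proves the claim. Now Lemma~\ref{lem:move} with $y=0$, followed by the induction hypothesis, gives
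\[
\sum_v d(v)\,\E_v\Phi_v^T\le\sum_v d(v)\,\E_v\Phi_v^A+70n\le70\,e(T)\,n. \qedhere
\]
\end{proof}

The main theorem and the Bollob\'as-Scott conjecture follow quickly.

\begin{theorem*}
Every $n$-vertex Eulerian digraph with more than $70kn$ edges contains a closable copy of every oriented tree with $k$ edges.
\end{theorem*}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Some component has average outdegree greater than $70k$, so we may suppose that the digraph $D$ is connected. Root the tree $T$ arbitrarily. By Lemma~\ref{lem:induction},
\[
\sum_v d(v)\,\E_v\Phi_v^T\le70kn<e(D)=\sum_v d(v).
\]
Hence there are a vertex $v$ and a labelling with $x_v=1$ for which $\Phi_v^T<1$. The vertex $v$ is free, so by Fact~\ref{fact:cost}(i) a copy of $T$ attaining $\Phi_v^T$ is closable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Let $k=\lceil d/70\rceil-1$, so that $70k<d$. If $k=0$, then any cycle is long enough, and one exists by Fact~\ref{fact:euler}(i). Otherwise Theorem~\ref{thm:main} gives a closable directed path with $k$ edges. Join its last vertex to its first by a path with no internal vertex on it. This gives a cycle of length at least $k+1\ge d/70$.
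\end{proof}

\section{Heavy cycles and fractional decompositions}
It remains to prove Theorem~\ref{thm:heavy}. For part (i) we apply Lemma~\ref{lem:move} just once, with the same cost functions on both sides. Part (ii) then follows by linear programming duality.

\begin{proof}[Proof of Theorem~\ref{thm:heavy}(i)]
The statement is trivial if $y=0$. Otherwise, after rescaling, it is enough to show that if $y\ge0$ and $y(C)\le1$ for every cycle $C$, then $y(D)\le140n$. Summing over components, we may suppose that $D$ is connected. Every edge lies on a cycle, so $y(e)\le1$ for all edges $e$.

Using the notation of Section~\ref{sec:trees}, define a cost function at each vertex $v$ by
\[
\Phi_v=\min_{P}\Big(\cost_v(V(P))-\tfrac12\min\big(y(P),2\big)\Big),
\]
where $P$ ranges over the paths ending at $v$. The one-vertex path has cost $0$ and gives the value $0$, while every path of cost $1$ gives a non-negative value. So the minimum is always attained by a path of cost less than $1$.

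Let $uv\in E(D)$, and take a labelling with $x_u=0$ and $x_v=1$. Choose a path $P$ attaining $\Phi_u$ with $\cost_u(V(P))<1$. By Fact~\ref{fact:cost}(i), $P$ is closable. It is therefore a single vertex or part of a cycle, and so $y(P)\le1$. By Fact~\ref{fact:cost}(ii), adding $uv$ to $P$ gives a path $P'$ ending at $v$ with $\cost_v(V(P'))\le\cost_u(V(P))+\spr(u,v)$. Since $y(P')=y(P)+y(uv)\le2$, we obtain
\[
\Phi_v+\tfrac12y(uv)\le\Phi_u+\spr(u,v).
\]
Apply Lemma~\ref{lem:move} with $\Psi_v=\Phi_v$ and with $y/2$ in place of $y$. The two sums of expectations cancel, leaving $y(D)/2\le70n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}(ii)]
Consider the linear program which minimises $\sum_C\lambda_C$ subject to $\lambda_C\ge0$ for every cycle $C$ and $\sum_{C\ni e}\lambda_C=1$ for every edge $e$. It is feasible by Fact~\ref{fact:euler}(i). By duality, its value is the maximum of $y(D)$ over all $y:E(D)\to\mathbb R$ such that $y(C)\le1$ for every cycle. Fix such a function $y$, which may now take negative values. We must show that $y(D)\le140n$.

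Let $D'$ be a spanning Eulerian subdigraph of $D$ with $y(D')$ as large as possible. Then $y(D')\ge y(D)$. Also $D'$ has no cycle of negative weight, since deleting one would increase $y(D')$. Let $\pi(v)$ be the least $y$-weight of a walk in $D'$ ending at $v$, which is finite because there are no negative cycles. Then
\[
y'(uv):=y(uv)+\pi(u)-\pi(v)\ge0\qquad\text{for all }uv\in E(D').
\]
The functions $y$ and $y'$ have the same sum on every Eulerian subdigraph of $D'$. In particular $y'(C)\le1$ for every cycle $C$ of $D'$. By part (i), or trivially if $D'$ has no edges, we have $y'(D')\le140n$. Hence $y(D)\le y(D')=y'(D')\le140n$.
\end{proof}

\end{document}
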